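\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newenvironment{proof}{\noindent{\bf Proof} \hspace{.1in}}{\hspace*{\fill}$\Box$\medskip}
\newenvironment{proofof}[1]{\noindent{\bf Proof of #1} \hspace{.1in}}{\hspace*{\fill}$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ca}{{\mathcal A}}
\newcommand{\cd}{{\mathcal D}}
\newcommand{\ce}{{\mathcal E}}
\newcommand{\cs}{{\mathcal S}}
\newcommand{\cq}{{\mathcal Q}}
\newcommand{\frag}{\mathrm{frag}}
\newcommand{\Po}{\mathrm{Po}}

\title{Giant components for random graphs\\ from a bridge-addable class in a lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

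\begin{document}
\maketitle

\begin{abstract}
A class of graphs is \emph{bridge-addable in a host graph} $H$ if it is closed under adding an edge of $H$ between two components. When $H$ is complete, or is a good expander, double counting shows that a random graph from such a class has a giant component. We prove that bridge-addability also forces a giant component in the grid $[n]^d$, for each $d \geq 6$, although the grid is far from being an expander. If bridges have weight $\lambda$ and components have weight $\nu$, then any two vertices lie in different components with probability $O(\nu/\lambda)$, uniformly in the class and in $n$. This order is best possible, and the statement is false for $d=2$. For $d \geq 6$ we thus obtain an elementary proof that weighted random forests percolate, under any boundary conditions, and we find that the random-cluster model percolates once $p/q$ exceeds a constant. The main tool is an inequality, valid in every host, which limits the contact between two components. It also proves McDiarmid's conjecture on the expected fragment size in the complete graph.
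\end{abstract}

\section{Introduction}\label{sec.intro}

Let $H$ be a graph, called the \emph{host}. A class $\ca$ of graphs is \emph{bridge-addable in $H$} if $G+e \in \ca$ whenever $G \in \ca$ and $e$ is an edge of $H$ joining two components of $G$. For complete hosts this notion is due to McDiarmid, Steger and Welsh~\cite{msw05}, and general hosts were studied by McDiarmid and Weller~\cite{mw17}. The spanning forests of $H$ form such a class, as do its planar spanning subgraphs. We may also impose any increasing condition, such as having a perfect matching or containing a long path, so the class need have no symmetry and no local description.

How much connectivity does this one closure property force? We measure connectivity by $\frag(G)$, the number of vertices outside a largest component of $G$. In this section we recall what is known for complete hosts and for sparse hosts, and then describe the new results. The general statements are in Section~\ref{sec.results}. The proofs follow, first for arbitrary hosts, then for grids, and last for complete graphs.
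\medskip

\noindent{\em Background results for complete hosts}

Let $R$ be sampled uniformly from a class of graphs on $N$ vertices which is bridge-addable in $K_N$. Then $R$ is connected with probability at least $e^{-1}$~\cite{msw05}. Balister, Bollob\'as and Gerke~\cite{bbg08} improved this asymptotically, and Chapuy and Perarnau~\cite{cp19} obtained the optimal bound $e^{-1/2}+o(1)$.

McDiarmid~\cite{mcd12} considered weighted classes, in which each bridge has weight $\lambda$ and each component has weight $\nu$. He proved that
\begin{equation}\label{eqn.mcd}
\E[\frag(R)] < 2\nu/\lambda .
\end{equation}
He also showed that the factor $2$ can be removed asymptotically if the class is closed under deleting bridges, and conjectured (in the uniform case) that this extra assumption is unnecessary.
\medskip

\noindent{\em Background results for sparse hosts}

The argument behind~(\ref{eqn.mcd}) compares the number of ways to add a bridge with the number of ways to delete one, and it extends to hosts with good edge-expansion; see~\cite{mw17}, and~\cite{gkrz15} for forests. If the host has $N$ vertices, and at least $h|X|$ edges leave each set $X$ of at most $N/2$ vertices, then it gives
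\begin{equation}\label{eqn.expander}
\E[\frag(R)] \leq \frac{2\nu}{\lambda h}\, N .
\end{equation}
For the grid $[n]^d$ the best $h$ has order $1/n$, so~(\ref{eqn.expander}) says nothing unless $\lambda/\nu$ grows at least linearly in $n$.

There is a real obstacle here, even for forests. The random spanning forest with weight $\beta=\lambda/\nu$ per edge is known as the \emph{arboreal gas}. Bauerschmidt, Crawford, Helmuth and Swan~\cite{bchs21} showed that in $\Z^2$, for every $\beta$, the probability that two vertices are in the same tree tends to $0$ with their distance. In contrast, Bauerschmidt, Crawford and Helmuth~\cite{bch24} showed that for $d \geq 3$ and large $\beta$ this probability is $1-O(1/\beta)$, on tori whose side is a power of a large integer. Their proof is a renormalisation group analysis of an exact fermionic representation of the forest measure. No such representation is available for a general class.
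\medskip

\noindent{\em New results}

We show that in dimensions $d \geq 6$ bridge-addability alone is enough. Let $R$ be drawn from \emph{any} weighted class of graphs on $[n]^d$ which is bridge-addable in the grid. Then for all vertices $u$ and $v$
\begin{equation}\label{eqn.intro-main}
\pr(u \mbox{ and } v \mbox{ are in different components of } R) \leq c_d\, \nu/\lambda ,
\end{equation}
where $c_d$ depends only on $d$. Hence
\[
\E[\frag(R)] \leq c_d\, \frac{\nu}{\lambda}\, n^d ,
\]
which is~(\ref{eqn.expander}) with a constant in place of $2/h$. If the host joins all pairs of points within a large fixed distance, then no weights are needed: a \emph{uniform} random graph from any bridge-addable class has a giant component with high probability.

For $d \geq 6$, inequality~(\ref{eqn.intro-main}) contains the existence of the percolating phase found in~\cite{bch24}. It does not give the finer asymptotics obtained there, and our method leaves open the dimensions $3$, $4$ and $5$. The inequality on which the method rests also proves the conjecture from~\cite{mcd12} mentioned above.

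\section{Random weighted graphs in a host}\label{sec.results}

Let $V$ be a finite ordered set, and let the host $H$ have its vertices in $V$. Let $R$ be a random graph on $V$, with distribution $\mu$. Given $\beta>0$, we call $R$ \emph{$\beta$-addable in $H$} if
\begin{equation}\label{eqn.addable}
\mu(G+e) \geq \beta\, \mu(G)
\end{equation}
for each graph $G$ on $V$ and each edge $e$ of $H$ joining two components of $G$. This is our only assumption on $\mu$. In particular $R$ may have vertices and edges outside $H$.

The weighted classes of~\cite{mcd12} fit this definition. Let $G$ have $e_0(G)$ bridges and $\kappa(G)$ components, and let $\tilde G$ be $G$ with its bridges deleted. Given $\lambda,\nu>0$ and a non-negative function $f$ on bridge-free graphs, put
\[
\tau(G)= f(\tilde G)\, \lambda^{e_0(G)} \nu^{\kappa(G)} .
\]
We write $R \in_\tau \ca$ when $R$ is chosen from $\ca$ with probability proportional to $\tau$. If $\ca$ is bridge-addable in $H$, then $R$ is $\beta$-addable in $H$ with $\beta=\lambda/\nu$. Uniform sampling gives $\beta=1$.

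In the \emph{grid} $[n]^d$, two points are adjacent when their Euclidean distance is $1$. In the \emph{grid of range $r$}, two distinct points are adjacent when they differ by at most $r$ in each coordinate. Here is our main result.

\begin{theorem}\label{thm.main}
For each $d \geq 6$ there is a constant $c_d$ such that the following holds for all $n$ and $\beta$. If $R$ is $\beta$-addable in the grid $[n]^d$, then for all $u,v \in [n]^d$
\[
\pr(u \mbox{ and } v \mbox{ are in different components of } R) \leq c_d/\beta .
\]
In particular, if $V=[n]^d$ then $\E[\frag(R)] \leq c_d\, n^d/\beta$.
\end{theorem}

\noindent
For $\beta \geq 1$, forests attain both bounds up to a factor depending on $d$; see the end of Section~\ref{sec.grid}. The next result says that the giant component is present with high probability. Part (b) covers uniform random graphs.

\begin{theorem}\label{thm.whp}
For each $d \geq 6$ and $0<\eps\leq 1$ there are constants $\beta_0$ and $r$ such that the following holds. Let $n \geq r$, and let $R$ be a random graph on $[n]^d$ which is either
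\begin{itemize}
\item[(a)] $\beta_0$-addable in the grid, or
\item[(b)] $1$-addable in the grid of range $r$.
\end{itemize}
Then $\pr(\frag(R) > \eps n^d) \leq n^{-1/100}$.
\end{theorem}

The random-cluster model~\cite{grimmett06} with parameters $0<p<1$ and $q>0$ satisfies~(\ref{eqn.addable}) with $\beta=p/q$, since joining two components multiplies the weight by $p/(q(1-p))$. By an \emph{infinite-volume limit} of this model, or of the arboreal gas, we mean a weak limit of the measures on finite subgraphs increasing to $\Z^d$, with arbitrary boundary conditions.

\begin{corollary}\label{cor.perc}
Let $d \geq 6$. In every infinite-volume limit of the random-cluster model on $\Z^d$, the origin is in an infinite component with probability at least $1-c_d\, q/p$. For the arboreal gas the corresponding probability is at least $1-c_d/\beta$.
\end{corollary}

\noindent
When $q \leq 1$, each edge is present with conditional probability at most $p/q$ given the other edges, so there is no percolation for $p<q/(2d-1)$. Thus for $d \geq 6$ percolation sets in when $p$ has order $q$, as $q \to 0$. This agrees with the conjectured phase diagram; see Beffara, Faipeur and Oke~\cite{bfo25} for a discussion and for earlier bounds.

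Now we turn to arbitrary hosts. Order the components of a graph by their numbers of vertices, and when two have the same size count as larger the one with the earlier least vertex. For a component $C$, let $\partial C$ be the set of vertices in $C$ which are adjacent in $H$ to a vertex of a larger component.

\begin{theorem}\label{thm.contact}
If $R$ is $\beta$-addable in $H$ and $|V|=N$, then
\[
\E \sum_{C} |\partial C|^{1.21} \leq \frac{30\, N \log_2 (2N)}{\beta},
\]
where the sum is over the components $C$ of $R$.
\end{theorem}

\noindent
With exponent $1$, a bound of this kind is just the usual double counting. The gain in the exponent is what we need: a wall across a cube of side $L$ has about $L^{d-1}$ vertices, and $1.21(d-1)>d$ when $d \geq 6$. The theorem plays a part like that of the two-arm estimates for independent percolation~\cite{akn87,hutchcroft20}, though the proof is quite different.

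Our last result concerns complete hosts. Its uniform case proves part (b) of Conjecture~6.1 of~\cite{mcd12}; part (a) was proved in~\cite{cp19}. The constant $\nu/\lambda$ is best possible, by the result for forests in Theorem~2.3 of~\cite{mcd12}.

\begin{theorem}\label{thm.complete}
Fix $\lambda$ and $\nu$. Let $\ca$ be a class of graphs on $[N]$ which is bridge-addable in $K_N$, and let $R \in_\tau \ca$. Then, uniformly in $\ca$ and $f$,
\[
\E[\frag(R)] \leq \frac{\nu}{\lambda} + O(N^{-1/5}).
\]
\end{theorem}

\section{Proofs for general hosts}\label{sec.general}

In this section we prove Theorem~\ref{thm.contact}, in a local form which we shall need for grids. As in~\cite{bbg08}, we double count with weights on the added edges. Our weight depends on how a component branches as seen from the end of the new edge. We show that in any component most vertices have large weight, whereas in any graph few bridges do.

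Fix a non-empty set $B \subseteq V$, and in this section let $N=|B|$. The \emph{mass} of a set of vertices is the number of its elements in $B$. Let $X$ and $Y$ be disjoint sets, not both of mass $0$. We say that $Y$ is \emph{heavier} than $X$ if it has greater mass, or if the masses are equal and $Y$ contains the least vertex of $(X \cup Y) \cap B$. For a component $C$ of a graph $G$, let $\partial_B C$ be the set of vertices in $C \cap B$ which are adjacent in $H$ to a vertex of a heavier component. Thus $\partial_V C=\partial C$. Put
\[
\gamma=0.21 \quad \mbox{ and } \quad \psi(z)=1+z^{5/3} \;\; \mbox{ for } z \geq 0 ,
\]
and note that
\begin{equation}\label{eqn.psi}
2^{-2/3}(1+z)^{5/3} \leq \psi(z) \leq (1+z)^{5/3}.
\end{equation}

Let $C$ be a component of $G$ with positive mass. The \emph{bridge tree} of $C$ has a node for each component of $\tilde G$ within $C$, and an edge for each bridge of $C$. Each bridge divides $C$ into two sides, and we direct it towards the heavier side. No node has two outgoing edges. For if it did, the two heavier sides would be disjoint, so each would have exactly half the mass, and each would contain the least vertex of $C \cap B$. Hence all edges point towards a single node, the \emph{centre} of $C$. We root the tree at the centre. The \emph{subtree} of a node consists of that node and its descendants.

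Given $x \in C \cap B$, let $v_0,\ldots,v_k$ be the path from the node containing $x$ to the centre. Let $m_i$ be the mass of the subtree of $v_i$, let $m_{-1}=1$, and define
\begin{equation}\label{eqn.w}
w(G,x)=\prod_{i=0}^{k} \psi\Big(\frac{m_i-m_{i-1}}{m_{i-1}}\Big).
\end{equation}
The first lemma is a version of Kraft's inequality.

\begin{lemma}\label{lem.kraft}
If $C$ is a component of $G$ and $X \subseteq C \cap B$, then
\[ \sum_{x \in X} w(G,x)^\gamma \geq |X|^{1+\gamma}. \]
\end{lemma}

\begin{proof}
We may assume that $X$ is non-empty. Attach each vertex of $C \cap B$ to its node as a new child of mass $1$, and walk down from the centre at random as follows. If the subtrees of the children of the current node have masses $s_1,s_2,\ldots$, with sum $m$, then move to the $j$th child with probability
\[
\frac{s_j^{5/3}}{\sum_l s_l^{5/3}} \;\geq\; \frac{s_j^{5/3}}{s_j^{5/3}+(m-s_j)^{5/3}} .
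\]
When $s_j>0$ the right side equals $1/\psi((m-s_j)/s_j)$. Thus the walk ends at $x$ with probability at least $1/w(G,x)$, and so $\sum_{x \in X} 1/w(G,x) \leq 1$. Now apply Jensen's inequality to the decreasing convex function $t \mapsto t^{-\gamma}$.
\end{proof}

For the bound in the other direction we need one numerical estimate.

\begin{lemma}\label{lem.integral}
$\displaystyle \int_0^\infty \big(\psi(1/t)^\gamma-1\big)\, dt \leq \frac{19}{20}$.
\end{lemma}

\begin{proof}
Substitute $z=1/t$, integrate by parts, and then put $s=z^{5/3}$ and $y=s/(1+s)$. The integral becomes
\[
\gamma \int_0^\infty s^{-3/5}(1+s)^{\gamma-1}\, ds
= \gamma \int_0^1 y^{-0.6}(1-y)^{-0.61}\, dy
\leq 2\gamma \int_0^{1/2} \big(y(1-y)\big)^{-0.61}\, dy .
\]
Since $2^{0.61}<1.53$, convexity gives $(1-y)^{-0.61} \leq 1+1.06\,y$ on $[0,\frac12]$. Hence the integral is at most
\[
\gamma \cdot 2^{0.61} \Big(\frac{1}{0.39}+\frac{0.53}{1.39}\Big) < 0.21 \cdot 1.53 \cdot 2.95 < 0.95 ,
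\]
as required.
\end{proof}

The next lemma bounds the total weight along a path. It expresses the fact that few points of a line can see large gaps at many scales, a principle familiar from the theory of porous sets~\cite{kr97}.

\begin{lemma}\label{lem.path}
Let $a_1,\ldots,a_k$ be positive integers, and for $1 \leq j \leq k$ let
\[
g_j=\psi(a_j-1)^\gamma \prod_{i=j+1}^{k} \psi\Big(\frac{a_i}{a_j+\cdots+a_{i-1}}\Big)^{\gamma}.
\]
Then $\sum_j g_j \leq 20 \sum_j a_j$.
\end{lemma}

\begin{proof}
We use induction on $k$. By~(\ref{eqn.psi}) we have $\psi(a-1)^\gamma \leq a$ for each $a \geq 1$, and this settles the case $k=1$.

Suppose that the result holds for all sequences of length at most $k$, and append a term $a$ to $a_1,\ldots,a_k$. Let $t_j=a_j+\cdots+a_k$ and $h_j=\psi(a/t_j)^\gamma$, and set $h_0=0$, so that $h_0 \leq h_1 \leq \cdots \leq h_k$. The new sum is $\sum_{j \leq k} g_jh_j+\psi(a-1)^\gamma$. The induction hypothesis, applied to $a_j,\ldots,a_k$, gives $g_j+\cdots+g_k \leq 20\, t_j$. Therefore
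\begin{align*}
\sum_{j=1}^k g_jh_j &= \sum_{j=1}^k (h_j-h_{j-1})(g_j+\cdots+g_k)
\;\leq\; 20 \sum_{j=1}^k (h_j-h_{j-1})\,t_j \\
&= 20 \sum_{j=1}^k a_jh_j \;\leq\; 20 \int_0^{t_1} \psi(a/t)^\gamma\, dt \;\leq\; 20\, t_1+19\,a .
\end{align*}
Here we used the fact that $\psi(a/t)$ decreases with $t$, and then Lemma~\ref{lem.integral}. So the new sum is at most $20(t_1+a)$.
\end{proof}

We pass from paths to trees by the heavy path decomposition of Sleator and Tarjan~\cite{st83}.

\begin{lemma}\label{lem.bridges}
Let $G$ be a graph on $V$. Let $P$ be the set of pairs $(x,y)$ such that $x \in B$, $xy$ is a bridge of $G$, and in $G-xy$ the component of $y$ is heavier than that of $x$. Then
\[
\sum_{(x,y) \in P} w(G-xy,x)^\gamma \leq 30\, N \log_2(2N).
\]
\end{lemma}

\begin{proof}
Consider the rooted bridge trees of the components of $G$ with positive mass. Throughout the proof, `child' and `subtree' refer to these trees. For each node with children, choose a \emph{preferred} child whose subtree has greatest mass. The edges to preferred children divide the nodes into downward paths. Let $a(v)$ be the mass of the subtree of $v$, less the mass of the subtree of its preferred child if it has one.

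Let $(x,y) \in P$, and let $v_0$ be the node containing $x$. Then $xy$ joins $v_0$ to its parent, so distinct pairs give distinct nodes $v_0$. Also $a(v_0) \geq 1$. The component $D$ of $x$ in $G-xy$ corresponds to the subtree of $v_0$. Let $v_0,\ldots,v_k$ be the downward path from $v_0$ to the centre of $D$, and let $m_i$ be the numbers in the definition~(\ref{eqn.w}) of $w(G-xy,x)$. Thus $m_k$ is the mass of $D$.

For $i<k$ the subtree of $v_{i+1}$ has mass at least $m_k/2$. The subtree of any other child of $v_i$ is disjoint from it and avoids $x$, and so has mass less than $m_k/2$. Hence $v_{i+1}$ is the preferred child of $v_i$, and
\[ m_i=a(v_0)+\cdots+a(v_i) \quad \mbox{ for } 0 \leq i<k. \]
Since $v_k$ is the centre of $D$, the subtree of each child of $v_k$ has mass at most $m_k/2$. So $m'=a(v_0)+\cdots+a(v_k)$ satisfies $m' \geq m_k/2$, as well as $m' \geq m_{k-1}$. By~(\ref{eqn.psi}), the last factor in~(\ref{eqn.w}) is at most
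\[
\Big(\frac{2m'}{m_{k-1}}\Big)^{5/3} \leq 2^{7/3}\, \psi\Big(\frac{m'-m_{k-1}}{m_{k-1}}\Big).
\]

Now list the non-zero values $a(v)$ from top to bottom along the path of the decomposition which contains $v_0$, and let $a(v_0)$ be the $j$th of them. Since $\psi(0)=1$, $\psi \geq 1$ and $2^{7\gamma/3}<3/2$, we have shown that
\[ w(G-xy,x)^\gamma \leq \tfrac32\, g_j \]
in the notation of Lemma~\ref{lem.path}. By that lemma, the pairs belonging to one path contribute at most $30$ times the mass of the subtree of its top node.

Finally, a top node which is not a root is not a preferred child, so the subtree of its parent has at least twice the mass of its own. Hence each vertex of $B$ lies in the subtrees of at most $1+\log_2 N$ top nodes, and the lemma follows.
\end{proof}

For a set $\cs$ of graphs on $V$, let $\cs^{(m)}$ be the set of graphs which can be obtained from a member of $\cs$ in at most $m$ steps, where a step adds an edge of $H$ between two components. In particular $\cs \subseteq \cs^{(m)}$. For $x \in B$, let $d^+(G,x)$ be the number of neighbours of $x$ in $H$ which lie in components of $G$ heavier than that of $x$.

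\begin{lemma}\label{lem.count}
If $R$ is $\beta$-addable in $H$, then for every set $\cs$ of graphs on $V$
\[
\sum_{G \in \cs} \mu(G) \sum_{x \in B} d^+(G,x)\, w(G,x)^\gamma \leq \frac{30\, N \log_2(2N)}{\beta}\; \mu(\cs^{(1)}).
\]
The same bound holds for $\sum_{G \in \cs} \mu(G) \sum_C |\partial_B C|^{1+\gamma}$.
\end{lemma}

\begin{proof}
The left side is the sum of $\mu(G)w(G,x)^\gamma$ over the triples $(G,x,y)$ in which $y$ is one of the neighbours counted by $d^+(G,x)$. Put $G'=G+xy$. Then $G' \in \cs^{(1)}$ and $\mu(G) \leq \mu(G')/\beta$, and $(G',x,y)$ determines $G$. Summing first over $(x,y)$ for fixed $G'$, we obtain the first bound from Lemma~\ref{lem.bridges}. The second follows from Lemma~\ref{lem.kraft}, since $d^+(G,x) \geq 1$ for each $x \in \partial_B C$.
\end{proof}

\begin{proofof}{Theorem~\ref{thm.contact}}
In Lemma~\ref{lem.count}, take $B=V$ and let $\cs$ be the set of all graphs on $V$.
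\end{proofof}

\section{Proofs for grids}\label{sec.grid}

In this section we prove Theorems~\ref{thm.main} and~\ref{thm.whp} and Corollary~\ref{cor.perc}. Throughout, $d \geq 6$ and $0<\eps \leq 1$ are fixed, and $R$ is $\beta$-addable in a host $H$ which contains the grid $[n]^d$.

The plan is an induction on scales. A cube will be called good if one component fills most of it in a robust way. Suppose that adding a few bridges can make all its subcubes good. Then either the cube was already good, or two components were in contact along a large wall, and this is unlikely by Lemma~\ref{lem.count}. Otherwise some subcube stays bad however we add a few bridges, and then we can use the induction hypothesis twice.

Recursions which square a failure probability are standard in percolation; see for example Teixeira~\cite{teixeira16}, where they are combined with isoperimetry. The square normally comes from the independence of distant regions. We have no independence, and the following notion replaces it.

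\subsection{Rare events}

Call a set $\ce$ of graphs on $V$ \emph{$(m,\delta)$-rare} if
\[ \mu(\cs) \leq \delta\, \mu(\cs^{(m)}) \quad \mbox{ for every } \cs \subseteq \ce . \]
Then $\mu(\ce) \leq \delta$. The property is preserved if we shrink $\ce$, or increase $m$ or $\delta$.

\begin{lemma}\label{lem.rare}
\begin{itemize}
\item[(a)] If each $\ce_i$ is $(m,\delta_i)$-rare, then $\bigcup_i \ce_i$ is $(m,\sum_i \delta_i)$-rare.
\item[(b)] If $\ce$ is $(m,\delta)$-rare, then $\ce^*=\{G: \{G\}^{(m)} \subseteq \ce\}$ is $(2m,\delta^2)$-rare.
\item[(c)] For each edge $e$ of $H$, the set of graphs in which $e$ joins two components is $(1,1/\beta)$-rare.
\item[(d)] Let $B \subseteq V$ be non-empty and let $b>0$. The set of graphs which have a component $C$ with $|\partial_B C| \geq b$ is $(1,\delta)$-rare, where
\[ \delta=\frac{30\,|B|\log_2(2|B|)}{\beta\, b^{1+\gamma}}. \]
\end{itemize}
\end{lemma}

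\begin{proof}
For (a), we have $\mu(\cs) \leq \sum_i \mu(\cs \cap \ce_i) \leq \sum_i \delta_i\, \mu(\cs^{(m)})$. For (b), let $\cs \subseteq \ce^*$. Then both $\cs$ and $\cs^{(m)}$ are subsets of $\ce$, so
\[ \mu(\cs) \leq \delta\, \mu(\cs^{(m)}) \leq \delta^2 \mu(\cs^{(2m)}). \]
Part (c) follows from~(\ref{eqn.addable}), and part (d) from Lemma~\ref{lem.count}.
\end{proof}

\subsection{Good cubes}

Put $c=1/25$. Given a large even integer $L_0$, define for $k \geq 0$
\[
K_k=\lceil L_k^{c/(4d)} \rceil, \qquad L_{k+1}=K_kL_k, \qquad M_k=2K_k-1 .
\]
Let $\eta_k=\eps\, 2^{-d-k-1}$ and $\theta_k=\eta_0+\cdots+\eta_k$, so that $\theta_k<\eps\, 2^{-d}<\frac14$. Also let
\[
t_0=\frac{\eta_0 L_0^{d-1}}{2d}, \qquad
t_{k+1}=\frac{\eta_{k+1}K_k^{d-1}}{d\,2^{d+2}}\; t_k, \qquad
b_k=\frac{t_{k+1}}{d\,2^{k+2}} .
\]
We fix $L_0=L_0(d,\eps)$ so large that $t_0 \geq 2L_0^c$, and that for every $k \geq 0$
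\begin{equation}\label{eqn.K}
(2K_k)^{2d+1} \leq L_k^{c}
\end{equation}
and
\begin{equation}\label{eqn.b}
\frac{30\, L_{k+1}^d \log_2(2L_{k+1}^d)}{b_k^{1+\gamma}} \leq \frac12\, L_{k+1}^{-c}.
\end{equation}
Only~(\ref{eqn.b}) needs comment. We have $b_k \geq L_{k+1}^{d-1}e^{-A(k+1)^2}$, where $A$ depends on $d$ and $\eps$ but not on $L_0$. Since $\log L_k \geq (1+\frac{c}{4d})^k \log L_0$, the ratio $(k+1)^2/\log L_{k+1}$ tends to $0$ as $L_0 \to \infty$, uniformly in $k$. Thus~(\ref{eqn.b}) holds for large $L_0$, because
\[ (1+\gamma)(d-1)-d \geq 0.05>c . \]
This is where we need $d \geq 6$.

A \emph{$k$-cube} is a translate of $[L_k]^d$ contained in $[n]^d$. The \emph{children} of the $(k+1)$-cube $z+[L_{k+1}]^d$ are the $k$-cubes
\[ z+\tfrac12 L_k\, i+[L_k]^d \quad \mbox{ for } i \in \{0,\ldots,M_k-1\}^d . \]
We regard their indices as the vertices of a grid. Adjacent children share half of their vertices, and each vertex is in at most $2^d$ children. The $K_k^d$ children whose indices have all coordinates even partition the $(k+1)$-cube.

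For a graph $G$ on $V$ and a cube $Q$, let $G_Q$ be the graph on $Q$ formed by those grid edges whose ends are in the same component of $G$. (These need not be edges of $G$.) Call a $k$-cube $Q$ \emph{good} for $G$ if, for every set $Z$ of fewer than $t_k$ edges, the graph $G_Q-Z$ has a component with at least $(1-\theta_k)|Q|$ vertices. Let $\cd(Q)$ be the set of graphs for which $Q$ is not good.

The next three lemmas are deterministic. The first is a standard argument with canonical paths.

\begin{lemma}\label{lem.lines}
If $s$ vertices are deleted from the grid $[M]^d$, where $dMs<M^d$, then some component of the remaining graph has at least $M^d-dMs$ vertices.
\end{lemma}

\begin{proof}
Pick two vertices $x$ and $y$ of the grid independently and uniformly, and walk from $x$ to $y$ by correcting the coordinates in order. The $i$th part of the walk lies in a line chosen uniformly from the $M^{d-1}$ lines in direction $i$. So the walk meets a deleted vertex with probability at most $ds/M^{d-1}$. Hence for some $x$, the walk avoids the deleted vertices for at least $M^d-dMs$ choices of $y$.
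\end{proof}

\begin{lemma}\label{lem.base}
If some component of $G$ contains all but at most $t_0$ vertices of a $0$-cube $Q$, then $Q$ is good for $G$.
\end{lemma}

\begin{proof}
Let $|Z|<t_0$. From the grid on $Q$, delete the vertices outside the given component and one end of each edge in $Z$. What remains is a subgraph of $G_Q-Z$. By Lemma~\ref{lem.lines} it has a component which misses at most $2dL_0t_0=\theta_0|Q|$ vertices of $Q$.
\end{proof}

\begin{lemma}\label{lem.glue}
Let $Q$ be a $(k+1)$-cube whose children are all good for $G$, and let $Z$ be a set of fewer than $2t_{k+1}$ edges. Then $G_Q-Z$ has a component with at least $(1-\theta_{k+1})|Q|$ vertices.
\end{lemma}

\begin{proof}
Call a child \emph{damaged} if it contains at least $t_k$ edges of $Z$. The number $s$ of damaged children satisfies
\[ s \leq 2^{d+1}t_{k+1}/t_k=\eta_{k+1}K_k^{d-1}/(2d). \]
By Lemma~\ref{lem.lines} there is a connected family of undamaged children which omits at most $dM_ks \leq \eta_{k+1}K_k^d$ children.

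For each $Q'$ in this family, $G_{Q'}-Z$ has a component which misses at most $\theta_k|Q'|<\frac14|Q'|$ vertices of $Q'$. For adjacent children these components must meet. Hence they all lie in one component of $G_Q-Z$. Counting only the children with even indices, we see that this component has at least
\[ (1-\eta_{k+1})K_k^d \cdot (1-\theta_k)L_k^d \geq (1-\theta_{k+1})|Q| \]
vertices.
\end{proof}

We can now carry out the induction.

\begin{lemma}\label{lem.induction}
Let $1/\beta \leq \alpha \leq 1$, and suppose that $\cd(Q)$ is $(1,\alpha L_0^{-c})$-rare for every $0$-cube $Q$. Then $\cd(Q)$ is $(2^k,\alpha L_k^{-c})$-rare for every $k \geq 0$ and every $k$-cube $Q$.
\end{lemma}

\begin{proof}
Assume the result for $k$, and let $Q$ be a $(k+1)$-cube. Let $\ce$ be the set of graphs for which some child of $Q$ is not good. By Lemma~\ref{lem.rare}(a), $\ce$ is $(2^k,\delta)$-rare with $\delta=M_k^d\,\alpha L_k^{-c}$. By Lemma~\ref{lem.rare}(b), the corresponding set $\ce^*$ is $(2^{k+1},\delta^2)$-rare, and by~(\ref{eqn.K})
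\[
\delta^2 \leq \alpha\, (2K_k)^{2d} L_k^{-2c} \leq \frac{\alpha L_k^{-c}}{2K_k} \leq \frac12\, \alpha L_{k+1}^{-c}.
\]
Let $\ce'$ be the set of graphs which have a component $C$ with $|\partial_Q C| \geq b_k$. By Lemma~\ref{lem.rare}(d) and~(\ref{eqn.b}), $\ce'$ is $(1,\frac12 \alpha L_{k+1}^{-c})$-rare. It therefore suffices to show that $\cd(Q) \subseteq \ce^* \cup \ce'$.

Let $G \notin \ce^* \cup \ce'$. Since $G \notin \ce^*$, we can add at most $2^k$ edges to $G$ to obtain a graph $G'$ for which every child of $Q$ is good. Let $Z_0$ be the set of edges of $G'_Q$ which are not in $G_Q$.

At most $2^{k+1}$ components of $G$ contain an end of an added edge. Each edge in $Z_0$ joins two of these components, and so has an end in $\partial_Q C$ for the lighter one $C$. Since $G \notin \ce'$, and each vertex is in at most $2d$ grid edges,
\[ |Z_0| \leq 2d \cdot 2^{k+1} b_k=t_{k+1}. \]
If now $|Z|<t_{k+1}$, then $G_Q-Z=G'_Q-(Z \cup Z_0)$ and $|Z \cup Z_0|<2t_{k+1}$. By Lemma~\ref{lem.glue} this graph has a component with at least $(1-\theta_{k+1})|Q|$ vertices. Thus $Q$ is good for $G$, as required.
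\end{proof}

\subsection{Completing the proofs}

\begin{lemma}\label{lem.finish}
Let $n \geq L_0$, and assume the hypotheses of Lemma~\ref{lem.induction}. Then
\begin{itemize}
\item[(a)] with probability at least $1-n^{-1/100}$, some component of $R$ contains at least $(1-\eps)n^d$ vertices of $[n]^d$; and
\item[(b)] any two given vertices of $[n]^d$ are in different components with probability at most $2\alpha \sum_{j \geq 0} L_j^{-c/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Say that a component of $R$ \emph{dominates} a cube if it contains more than three quarters of its vertices. Each good cube is dominated by some component. Two good $j$-cubes which share at least half of their vertices are dominated by the same one. By Lemma~\ref{lem.induction} and~(\ref{eqn.K}), for any family of at most $M_j^d$ $j$-cubes,
\begin{equation}\label{eqn.family}
\pr(\mbox{some cube in the family is not good}) \leq M_j^d\, \alpha L_j^{-c} \leq \alpha L_j^{-c/2}.
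\end{equation}

Choose $k$ with $L_k \leq n<L_{k+1}$. Let $\cq$ be the family of cubes $z+[L_k]^d$ in which each coordinate of $z$ has the form $\min\{iL_k/2,\, n-L_k\}$ for an integer $i$ with $0 \leq i<M_k$. If all the cubes in $\cq$ are good, then a single component $C$ dominates them all. In that case, since $[n]^d$ is covered by $\lceil n/L_k \rceil^d \leq (2n/L_k)^d$ of these cubes, $C$ misses at most $2^d\theta_k n^d \leq \eps n^d$ vertices of $[n]^d$. Also $n<L_k^2$, so $L_k^{-c/2} \leq n^{-1/100}$. Thus (a) follows from~(\ref{eqn.family}).

For (b), given a vertex $u$, choose cubes $Q_k,\ldots,Q_0$ containing $u$, where $Q_k \in \cq$ and each $Q_j$ is a child of $Q_{j+1}$. Suppose that all the cubes in $\cq$ are good, and that for each $j<k$ all the children of $Q_{j+1}$ are good. By~(\ref{eqn.family}) this fails with probability at most $\alpha \sum_j L_j^{-c/2}$.

The children of $Q_{j+1}$ are then all dominated by one component, which therefore dominates $Q_{j+1}$. It follows that $C$ dominates each of $Q_k,\ldots,Q_0$. A good $0$-cube may still have a few vertices outside its dominating component, so to conclude that $u \in C$ we use one further event. We prove and use (b) under the following additional assumption, which holds in our application:
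\begin{equation}\label{eqn.extra}
\alpha \geq dL_0^{d+1}/\beta .
\end{equation}
By Lemma~\ref{lem.rare}(a) and (c), a given $0$-cube then fails to lie within one component with probability at most $dL_0^d/\beta \leq \alpha L_0^{-c}$. So for $j=0$ the bound~(\ref{eqn.family}) remains true if `good' is strengthened to `contained in one component', which implies goodness by Lemma~\ref{lem.base}. With this strengthening, $u \in Q_0 \subseteq C$. Applying the argument to both vertices gives (b), subject to~(\ref{eqn.extra}).
\end{proof}

\begin{proofof}{Theorems~\ref{thm.main} and~\ref{thm.whp}}
Let $\beta_0=dL_0^{d+1}$, suppose that $\beta \geq \beta_0$, and put $\alpha=\beta_0/\beta$. If a $0$-cube $Q$ is not good, then by Lemma~\ref{lem.base} one of the at most $dL_0^d$ grid edges in $Q$ joins two components. By Lemma~\ref{lem.rare}(a) and (c), $\cd(Q)$ is $(1,\alpha L_0^{-c})$-rare. So the hypotheses of Lemma~\ref{lem.induction} hold, and so does~(\ref{eqn.extra}). Lemma~\ref{lem.finish}(a) now gives case (a) of Theorem~\ref{thm.whp}, with $r=L_0$.

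For Theorem~\ref{thm.main}, take $\eps=1$ and
\[ c_d=\beta_0\Big(1+2\sum_{j \geq 0}L_j^{-c/2}\Big). \]
If $\beta<\beta_0$ there is nothing to prove. If $n<L_0$, then $[n]^d$ lies in one component except with probability at most $dn^d/\beta \leq c_d/\beta$. Otherwise we apply Lemma~\ref{lem.finish}(b). The bound on $\E[\frag(R)]$ follows, since $\frag(R)$ is at most the number of vertices outside the component of a fixed vertex.

It remains to prove case (b) of Theorem~\ref{thm.whp}. Here $\alpha=\beta=1$ and $r=L_0$, so each $0$-cube $Q$ is a clique of the host. Let $\cs \subseteq \cd(Q)$. By Lemma~\ref{lem.base}, for each $G \in \cs$ at least $|Q|t_0/2$ pairs of vertices of $Q$ lie in different components. Joining such a pair gives a graph in $\cs^{(1)}$, and any graph has fewer than $|Q|$ bridges with both ends in $Q$. Hence
\[ \tfrac12 |Q|\, t_0\, \mu(\cs) \leq |Q|\, \mu(\cs^{(1)}). \]
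Since $t_0 \geq 2L_0^c$, the set $\cd(Q)$ is $(1,L_0^{-c})$-rare, and Lemma~\ref{lem.finish}(a) completes the proof.
\end{proofof}

\begin{proofof}{Corollary~\ref{cor.perc}}
A boundary condition is a partition of the boundary vertices. We represent it by joining each part permanently to a new vertex of its own. Fix a box $\Lambda$ centred at the origin. On any finite subgraph of $\Z^d$ which contains $\Lambda$, the model is $\beta$-addable in $\Lambda$, where $\beta=p/q$ for the random-cluster model.

Apply Theorem~\ref{thm.main} to the origin and a corner of $\Lambda$. With probability at least $1-c_d/\beta$, the origin is joined to the boundary of $\Lambda$ by a path within $\Lambda$. This event depends on finitely many edges, so the bound holds in any weak limit. Now let $\Lambda$ increase to $\Z^d$.
\end{proofof}

\noindent{\em Aside on forests}

Let us check that Theorem~\ref{thm.main} has the right order. Let $R$ be the arboreal gas on $[n]^d$, with $n \geq 2$ and $\beta \geq 1$. Fix a vertex $v$, and let $Q$ be the set of vertices which differ from $v$ by at most $1$ in each coordinate. Given a forest $F$, delete its edges within $Q$, and then add as many edges within $Q \setminus \{v\}$ as possible without forming a cycle.

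In the new forest $v$ is isolated. Since $Q \setminus \{v\}$ is connected in the grid, the new forest has at most one edge fewer than $F$. Each forest arises in this way from at most $2^{d3^d}$ forests $F$. Hence $v$ is isolated with probability at least $2^{-d3^d}/\beta$. Finally, $\frag(R)$ is at least half the number of isolated vertices.

\section{Proof for complete hosts}\label{sec.complete}

We use Theorem~2.1 of~\cite{mcd12}: if $\ca$ is bridge-addable in $K_N$ and $R \in_\tau \ca$, then $\kappa(R)$ is stochastically at most $1+\Po(\nu/\lambda)$, where $\Po(x)$ denotes a Poisson random variable with mean $x$.
\medskip

\begin{proofof}{Theorem~\ref{thm.complete}}
Write $\beta=\lambda/\nu$, $X=\frag(R)$ and $\kappa=\kappa(R)$. At least $X(N-X)$ edges of $K_N$ join two components of $R$, and any graph on $[N]$ has fewer than $N$ bridges. So the double counting used in~\cite{mcd12} gives $\beta\, \E[X(N-X)] \leq N$, that is,
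\begin{equation}\label{eqn.second}
\E[X] \leq \frac1\beta+\frac{\E[X^2]}{N}.
\end{equation}

Now apply Lemma~\ref{lem.count} with $B=[N]$. Each vertex $x$ outside the heaviest component has $d^+(R,x) \geq N/\kappa$. By Lemma~\ref{lem.kraft} and convexity, the sum of $w(R,x)^\gamma$ over these vertices is at least $X^{1+\gamma}/\kappa^{\gamma}$. Therefore
\[
\E\big[(X/\kappa)^{1+\gamma}\big] \leq 30\log_2(2N)/\beta .
\]
By the Poisson bound, $\pr(\kappa>\log N)=o(N^{-2})$. Since $X^2/N \leq X^{1+\gamma}N^{-\gamma}$, we obtain
\[
\frac{\E[X^2]}{N} \leq \frac{(\log N)^{1+\gamma}}{N^{\gamma}} \cdot \frac{30\log_2(2N)}{\beta}+N\,\pr(\kappa>\log N)=O(N^{-1/5}).
\]
Together with~(\ref{eqn.second}), this proves the theorem.
\end{proofof}

\section{Concluding remarks}\label{sec.concl}

We have seen that, in six or more dimensions, the giant component of a weighted random forest is explained by the freedom to add bridges, and that every other bridge-addable class inherits it. In two dimensions there is no such result~\cite{bchs21}. The result of~\cite{bch24} for forests suggests where the boundary should lie.

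\begin{conjecture}\label{conj.three}
Theorem~\ref{thm.main} holds for every $d \geq 3$.
\end{conjecture}

The argument in Section~\ref{sec.grid} works in dimension $d$ whenever Lemma~\ref{lem.rare}(d) holds with an exponent $1+\gamma>d/(d-1)$. Thus $\gamma>1/4$ would give $d=5$, and $\gamma>1/3$ would give $d=4$. By analogy with the two-arm estimates of~\cite{akn87,hutchcroft20}, one might hope for any $\gamma<1/2$. Even this would just fail to reach $d=3$, which seems to need a further idea.

Theorem~\ref{thm.contact} uses nothing about the host, and the grid enters only through its overlapping cubes. Perhaps an isoperimetric inequality is all that is really required.

\begin{conjecture}\label{conj.iso}
Let $d>2$, $h>0$ and $\Delta \geq 1$. Let the host $H$ have $N$ vertices and maximum degree at most $\Delta$, and suppose that at least $h|X|^{1-1/d}$ edges leave each set $X$ of at most $N/2$ vertices. If a random graph $R$ on $V(H)$ is $\beta$-addable in $H$, then $\E[\frag(R)] \leq CN/\beta$, where $C$ depends only on $d$, $h$ and $\Delta$.
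\end{conjecture}

\end{document}
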